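\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pf}{\noindent{\it Proof.} -- }
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Localization by almost short-range potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension $d\ge2$ we construct a smooth non-negative potential which is $O(|x|^{-\rho})$, together with its derivatives, for all $\rho<1$, and for which the Schr\"odinger operator has an orthonormal basis of eigenfunctions from the Schwartz class. The exponent $1$ is optimal. In the plane, moreover, wave packets of bounded energy do not spread. The proof relies on a mirror which is made of very weak potentials but reflects all energies of a given interval with an error smaller than any power of its size.
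\end{abstract}

\noindent{\bf Contents}\\
1. Introduction\\
2. The transversal operators\\
3. The longitudinal filter\\
4. The mirror\\
5. The point spectrum

\section{Introduction}

The Schr\"odinger operator $H=-\Delta+V(x)$ in the space $L_2(\R^d)$, where $V$ is real and
\begin{equation}
|V(x)|\le C(1+|x|)^{-\rho},
\label{dec}\end{equation}
has essential spectrum $[0,\infty)$ for any $\rho>0$. If $\rho>1$, its positive spectrum is absolutely continuous and the wave operators are complete \cite{Ag}. In the long-range case $\rho\le1$ one usually requires that
\begin{equation}
|\partial^\alpha V(x)|\le C_\alpha(1+|x|)^{-\rho-|\alpha|}.
\label{lr}\end{equation}
Modified wave operators and the scattering matrix can then be expressed through pseudo-differential operators with oscillating symbols, whose calculus was developed in \cite{Y1}. Already the phases of these symbols are constructed with the help of (\ref{lr}). This leaves open the question whether any scattering takes place under assumption (\ref{dec}) alone.

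For $d=1$ the absolutely continuous spectrum survives if $\rho>1/2$ \cite{CK,Re}, and even if $V\in L_2$ \cite{DK}, while for $\rho<1/2$ the spectrum may be pure point \cite{KU}. Simon \cite{S2} conjectured that it survives in any dimension if
\begin{equation}
\int V^2(x)(1+|x|)^{1-d+\sigma}dx<\infty
\label{Sim}\end{equation}
for $\sigma=0$; this would cover all $\rho>1/2$. Positive results are known under additional assumptions of oscillation or of angular smoothness, see \cite{LNS,D1,P} and the survey \cite{D2}. Recently Becker and Yang \cite{BY} disproved the conjecture. For every $d\ge2$ and $\sigma<1/3$ they found a bounded potential satisfying (\ref{Sim}) for which the spectrum is pure point. Their potentials are small in the mean, and no estimate of the form (\ref{dec}) is asserted for them.

We show that for $d\ge2$ complete localization is possible arbitrarily close to the short-range class.

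\begin{theorem}\label{Main}
Let $d\ge2$. There exists a potential $V\in C^\infty(\R^d)$, $V\ge0$, such that
\begin{equation}
|\partial^\alpha V(x)|\le C_{\alpha,\rho}(1+|x|)^{-\rho}\quad\mbox{for all }\alpha\mbox{ and all }\rho<1,
\label{all}\end{equation}
and $L_2(\R^d)$ has an orthonormal basis of eigenfunctions of $H$ which belong to the Schwartz class. Moreover, for all $A>0$ and $k>0$,
\begin{equation}
\sup_{t\in\R}\big\||x|^ke^{-itH}{\bf 1}_{[0,A]}(H)f\big\|<\infty .
\label{dyn}\end{equation}
Here $f\in C_0^\infty(\R^d)$ is arbitrary if $d=2$; if $d\ge3$, it is supposed to contain only finitely many spherical harmonics with respect to rotations about the $x_1$-axis.
\end{theorem}

This potential satisfies (\ref{Sim}) for all $\sigma<1$, whereas for $\sigma>1$ the wave operators exist by Cook's method \cite{RS}. So the critical exponents for localization are $\rho=1$ in (\ref{dec}) and $\sigma=1$ in (\ref{Sim}). We do not treat these borderline values themselves.

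\medskip

A potential obeying (\ref{all}) is too weak to be a wall. Our mirror uses a centrifugal barrier instead, and it consists of three parts. In the first one, a lattice of angular wells distributes the outgoing wave among many radial waveguides. In the second, the mode of each guide is turned into an oscillating eigenfunction of the Wigner--von Neumann type \cite{NW}. The potential which holds such a mode can be much smaller than its transversal energy. In the third part the guide is a narrowing wedge. Its transversal energy grows as the inverse square of the distance to the apex, and so every energy of a given interval meets a turning point.

The angular lattice and the final use of spectral averaging are close to the ideas of \cite{BY}, where, however, the reflection is produced by periodic barriers placed across the channels. A transversal eigenvalue plays the role of an effective potential also in Yafaev's examples of new channels of scattering \cite{Y2}. Guiding by Bragg reflection is familiar in optics \cite{YY}.

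\medskip

In Section 2 we construct the one-dimensional operators which describe the cross-sections of the mirror, and we find gaps in their spectra. In Section 3 we show that transitions across such gaps are negligible. This is usually done by adiabatic expansions (see \cite{PST}). We use instead spectral projections of an auxiliary operator in the longitudinal variable, which requires no separate study of turning points. The mirror is assembled in Section 4. In Section 5 we put infinitely many mirrors one after another and prove Theorem~\ref{Main}.

\section{The transversal operators}

{\bf 2.1.} Write $x=(x_1,x')$ and $z=x_1+i|x'|$. All potentials below are {\it axial}, that is, they depend on $z$ only. Let ${\cal Y}$ be a spherical harmonic of degree $m$ on ${\mathbb S}^{d-2}$; for $d=2$ the values $m=0,1$ correspond to even and odd functions of $x'$. The functions $|x'|^{1-d/2}u(z){\cal Y}(x'/|x'|)$ form a {\it sector of type $m$}. The space $L_2(\R^d)$ is an orthogonal sum of sectors. Each of them reduces $H$, and $H$ acts on $u$ as
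\begin{equation}
-\Delta_z+(\nu^2-1/4)(\im z)^{-2}+V(z),\qquad \nu=m+(d-3)/2 .
\label{half}\end{equation}

Fix $m$, let $n$ be a large integer and put $N=n+\nu+1/2$. Positive constants $c$, $C$ do not depend on $n$. In the variable $y=N\arg z$ the angular part of (\ref{half}) is
\[
T_0=-\partial_y^2+(\nu^2-1/4)\big(N\sin(y/N)\big)^{-2},\qquad 0<y<\pi N .
\]
Its eigenfunctions are $e_j=\sin^{\nu+1/2}(y/N)P_j^{(\nu,\nu)}(\cos(y/N))$, $j\ge0$, where $P_j^{(\nu,\nu)}$ are the Jacobi polynomials, and its eigenvalues are $(j+\nu+1/2)^2N^{-2}$. In particular, $T_0\geq 0$ and $T_0e_n=e_n$.

Let $y_1<\dots<y_n$ be the zeros of $e_n$. The point $y_1=\pi N-y_n$ tends to the first positive zero of the Bessel function of order $\nu$ (\cite{Sz}, Theorem 8.1.2). By the Sturm comparison theorem, the distances between the points $0,y_1,\dots,y_n,\pi N$ are therefore at least $10\kappa$ for some constant $\kappa\in(0,1/2)$. The Gauss--Jacobi quadrature is exact for polynomials of degree $2n-1$, and its weights are $O(n^{-1}\sin^{2\nu+1}(y_j/N))$ (\cite{Sz}, \S15.3). Hence
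\begin{equation}
\|f\|^2\le C\sum_j|f(y_j)|^2\quad{\rm if}\quad f\in{\rm span}\{e_0,\dots,e_{n-1}\}.
\label{quad}\end{equation}
Put $I_j=[y_j-\kappa,y_j+\kappa]$. Since $(T_0f,f)\ge\|f'-e_0^{-1}e_0'f\|^2$ and $e_0^{-1}e_0'$ is uniformly bounded on the intervals $I_j$, we also have
\begin{equation}
\sum_j\int_{I_j}|f'|^2dy\le C\big((T_0f,f)+\|f\|^2\big).
\label{H1}\end{equation}

{\bf 2.2.} Let $0<\delta\le\kappa/2$, and let $s$ be a smooth odd non-decreasing function which equals $1$ for $y\ge\delta$. The function $U=1-s^2+s'$ is non-negative and is supported in $[-\delta,\delta]$, and $2\le\int U\le3$. The operator $-\partial_y^2-U$ has the ground state $\exp(-\int_0^ys)$ with eigenvalue $-1$. For $b>0$ we set $\tilde b=\max\{b,1\}$ and put wells at the zeros of $e_n$:
\[
W_b(y)=b\tilde b\Big(C_0-\sum_jU(\tilde b(y-y_j))\Big).
\]
The constant $C_0$ will be chosen in subsection 2.3.

\begin{lemma}\label{Lat}
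If $\delta$ is small enough, then there exists $c_1\in(0,1/4)$, independent of $b$, $n$ and $C_0$, such that the distance from the point
\[
\mu(b)=C_0b\tilde b+1-2c_1b/\tilde b
\]
to the spectrum of $T_0+W_b$ is at least $c_1b/\tilde b$. Exactly $n$ eigenvalues lie below $\mu(b)$. For $b\ge1$ they are equal to $(C_0-1)b^2+O(1)$, uniformly in $b$ and $n$.
\end{lemma}

\pf Put $\tilde W=C_0b\tilde b-W_b$. For $f\in{\rm span}\{e_0,\dots,e_{n-1}\}$ we have $(T_0f,f)\le\|f\|^2$, and
\[
|f(y)|^2\ge\tfrac12|f(y_j)|^2-\delta\int_{I_j}|f'|^2\quad{\rm if}\quad|y-y_j|\le\delta .
\]
By (\ref{quad}) and (\ref{H1}), it follows that $(\tilde Wf,f)\ge3c_1b\|f\|^2$ for some $c_1\in(0,1/4)$ and all small $\delta$. So $T_0-\tilde W$ has at least $n$ eigenvalues not exceeding $1-3c_1b/\tilde b$.

Suppose next that $f(y_j)=0$ for all $j$. Then $(T_0f,f)\ge\|f\|^2$, because $e_n$ is the ground state on each of its nodal intervals. On the $j$-th well $|f(y)|^2\le\delta\tilde b^{-1}\int_{I_j}|f'|^2$, so that $(\tilde Wf,f)\le C\delta b\tilde b^{-1}(T_0f,f)$. If $C\delta\le c_1$, then $T_0-\tilde W\ge1-c_1b/\tilde b$ on this subspace of codimension $n$.

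Finally, let $b\ge1$. On $I_j$ the operator $T_0-\tilde W$ differs from $-\partial_y^2-b^2U(b(y-y_j))$ by a uniformly bounded potential. Choose a partition of unity $\theta_0^2+\theta_1^2+\dots+\theta_n^2=1$ with uniformly bounded derivatives, where $\theta_j$, $j\ge1$, is supported in $I_j$ and equals $1$ on the $j$-th well. The IMS localization formula gives $T_0-\tilde W\ge-b^2-C$. The ground states of the wells multiplied by $\theta_j$ are $n$ trial functions with disjoint supports and with energies at most $-b^2+C$. $\quad\Box$

\medskip

{\bf 2.3.} Now we deform a single well into a weak oscillating potential, prescribing the eigenfunction. Let $\omega$ be a smooth non-decreasing function such that $\omega(y)+\omega(-y)=1$ and $\omega(y)=0$ for $y\le-1/2$. For $\ell\ge0$ put
\[
\varphi(y)=\int_{-y}^y\omega(y'-\ell)\,dy' .
\]
This function is odd, it vanishes for $|y|\le\ell-1/2$ and equals $y-\ell$ for $y\ge\ell+1/2$. In particular, $|\varphi|\le1/2$ wherever $\varphi'\ne1$. If $\ell=0$, then $\varphi(y)=y$. Set
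\[
\phi=e^{-S}\cos\varphi,\qquad S(y)=\beta\int_0^ys\cos^2\varphi\,dy' .
\]
A direct calculation shows that $-\phi''+{\cal W}_{\beta,\ell}\phi=\phi$, where
\[
{\cal W}_{\beta,\ell}=1-\varphi'^2-\varphi''\tan\varphi+2\beta s\varphi'\sin2\varphi-\beta s'\cos^2\varphi+\beta^2s^2\cos^4\varphi .
\]
We use only the parameters $\beta=1$, $\ell\ge0$ and $0<\beta\le1$, $\ell=0$. In the first case ${\cal W}_{1,\ell}$ is bounded together with all derivatives in $y$ and $\ell$, and
\begin{equation}
{\cal W}_{1,\ell}(y)=2-U(y)\quad{\rm for}\quad|y|\le\ell-1/2 .
\label{match}\end{equation}
In the second case ${\cal W}_{\beta,0}$ is a polynomial in $\beta$ without a constant term, and its coefficients are bounded together with all derivatives. Thus always $|{\cal W}_{\beta,\ell}|\le C_1\beta$. We set $C_0=C_1+2$; then $W_b\ge0$ according to (\ref{match}).

\begin{lemma}\label{Gui}
Let ${\cal T}=-\partial_y^2+{\cal W}_{\beta,\ell}$ in $L_2(\R)$. There exists $c_2\in(0,1/4)$, independent of $\beta$ and $\ell$, such that
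\begin{equation}
\|({\cal T}-1)f\|\ge4c_2\beta\|f\|\quad{\rm if}\quad f\in H^2(\R),\quad f(0)=0 .
\label{coer}\end{equation}
In particular, the spectrum of ${\cal T}$ in the interval $|\mu-1|<4c_2\beta$ consists of the simple eigenvalue $1$.
\end{lemma}

\pf Put $\varrho=(\phi^2+\phi'^2)^{1/2}$. Since $\phi'=-e^{-S}(\varphi'\sin\varphi+\beta s\cos^3\varphi)$, the function $\varrho e^S$ lies between two positive constants. Therefore
\begin{equation}
\varrho(y')\le Ce^{-c\beta(y'-y)}\varrho(y),\qquad0\le y\le y' .
\label{dich}\end{equation}
Let $g=({\cal T}-1)f$, $\xi=\phi f'-\phi'f$ and $\eta=\varrho^{-2}(\phi f+\phi'f')$. Then $f=\eta\phi-\varrho^{-2}\xi\phi'$ and
\[
\xi'=-\phi g,\qquad\eta'=\varrho^{-4}(\phi^2-\phi'^2){\cal W}_{\beta,\ell}\,\xi-\varrho^{-2}\phi'g .
\]
Moreover, $\xi(+\infty)=0$ and $\eta(0)=0$. We integrate the first equation from $+\infty$ and the second from $0$. By (\ref{dich}) and Young's inequality, in $L_2(\R_+)$
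\[
\|\xi/\varrho\|\le C\beta^{-1}\|g\|,\qquad\|\varrho\eta\|\le C\beta^{-1}\big(C_1\beta\|\xi/\varrho\|+\|g\|\big).
\]
The negative half-line is treated in the same way. Since $|f|\le\varrho|\eta|+|\xi|/\varrho$, we obtain (\ref{coer}). The last assertion follows because any two-dimensional subspace of $H^2(\R)$ contains a non-zero function vanishing at the origin. $\quad\Box$

\section{The longitudinal filter}

{\bf 3.1.} All objects of this section depend on a large parameter $N$, and $B=N^\epsilon$ for a fixed $\epsilon>0$. We call a number, a vector or an operator {\it tempered} if its norm is $O(N^k)$ for some $k$, and {\it negligible} if this holds for all $k<0$. We write $f\approx g$ if $f-g$ is negligible. These estimates are uniform in all other parameters.

Let $J$ be a smooth function with tempered supremum, let $0\le E\le A$ with $A$ fixed, and put
\[
M=\partial_t^2+EJ^2(t).
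\]
This operator is self-adjoint in $L_2(\R)$ and is bounded from above by a tempered number. We let it act also on functions with values in a Hilbert space ${\mathfrak h}$, and we denote by $P(\cdot)$ its spectral measure.

Fix a point $t_0$ and positive numbers $L\ge1$, $p\ge1$, $\gamma$ such that $L$, $p$ and $\gamma^{-1}$ are tempered. An assumption is said to hold {\it near $t_0$} if it holds for $|t-t_0|\le CL$, with any fixed $C$, when $N$ is large. We suppose that
\begin{equation}
\gamma\le Cp^2,\qquad p/L\le C\gamma/B,\qquad|\partial_t^kJ^2|\le C_kp^2L^{-k}\quad\mbox{near }t_0,\quad k\ge0 .
\label{sc}\end{equation}
In particular, $pL\ge cB$. Denote by ${\cal A}$ the class of operators
\[
a=\sum_{i=0}^{i_0}a_i(t)(p^{-1}\partial_t)^i,\qquad\|\partial_t^ka_i\|\le C_kL^{-k},
\]
whose coefficients are bounded operators in ${\mathfrak h}$ vanishing for $|t-t_0|\ge CL$. This class is closed under taking adjoints. It follows from (\ref{sc}) that $[M,a]\in pL^{-1}{\cal A}$, and the order of $[M,a]$ is at most $i_0+1$. The interior elliptic estimate for $h^{-1}M$ in the variable $h^{1/2}t$ shows that
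\begin{equation}
\|aP([-h,h])\|\le C(h/p^2)^{i_0/2},\qquad h\ge p^2 .
\label{ell}\end{equation}
The letter $\chi$ always denotes a real scalar function from ${\cal A}$.

\begin{lemma}\label{Pse}
Let $a\in{\cal A}$, $|\mu_1|+|\mu_2|\le Cp^2$ and $\mu_2-\mu_1\ge c\gamma$. Put $P_-=P((-\infty,\mu_1])$ and $P_+=P([\mu_2,\infty))$. Then $P_-aP_+$ and $P_+aP_-$ are negligible.
\end{lemma}

\pf Let $X\subset[-h,h]$ be an interval lying to the right of $\mu_1+\gamma'$, where $\gamma'>0$ and $h\ge p^2$. Since
\[
P_-aP(X)=-\int_0^\infty e^{\tau M}P_-[M,a]P(X)e^{-\tau M}d\tau ,
\]
we have $\|P_-aP(X)\|\le\|P_-[M,a]P(X)\|/\gamma'$. Repeating this $k$ times and using (\ref{ell}), we find that
\[
\|P_-aP(X)\|\le C_k\big(h^{1/2}/(L\gamma')\big)^k(h/p^2)^{i_0/2}.
\]
The spectrum of $M$ in $[\mu_2,\infty)$ is covered by one such interval with $h=C'p^2$, $\gamma'=c\gamma$, and by $O(\log N)$ intervals $(h/2,h]$ with $\gamma'=h/4$. For all of them $h^{1/2}/(L\gamma')\le C/B$. The second operator is treated by passing to adjoints. $\quad\Box$

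\medskip

Thus $a$ almost commutes with a spectral projection on vectors which have no spectrum near the ends of the interval. Namely, let $X$ be an interval or a half-line whose finite ends are $O(p^2)$, and let $\Gamma$ be the $c\gamma$-neighbourhood of these ends. Then, for $f$ in the domain of $a$,
\begin{equation}
aP(X)f\approx P(X)af\quad\mbox{if $f$ is tempered and }P(\Gamma)f\approx0 .
\label{com}\end{equation}
It suffices to consider $P=P((-\infty,\mu))$. We write $[a,P]=(I-P)aP-Pa(I-P)$ and apply Lemma~\ref{Pse} to the parts of $f$ lying to the left and to the right of $\Gamma$. For $P(\Gamma)f$ we use (\ref{ell}).

The next lemma describes the classically forbidden region.

\begin{lemma}\label{For}
If $c\gamma\le\mu\le Cp^2$ and $EJ^2\le\mu/2$ on $\supp\chi$, then $P([\mu,\infty))\chi$ is negligible.
\end{lemma}

\pf Let $g=\chi P([\mu,\infty))f$, $\|f\|=1$. The vector $Mg$ is tempered, and $g_1=P((-\infty,3\mu/4))g$ is negligible by Lemma~\ref{Pse}. Since
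\[
\tfrac34\mu\|g-g_1\|^2-\|Mg\|\,\|g_1\|\le(Mg,g)\le\tfrac12\mu\|g\|^2,
\]
the vector $g$ is negligible. $\quad\Box$

\medskip

{\bf 3.2.} Now let ${\mathfrak h}=L_2(\Omega)$ for an interval $\Omega$, and let $T$ be a self-adjoint Schr\"odinger operator in ${\mathfrak h}$. Suppose that a function $u(t,y)$ satisfies, near $t_0$ and for $y$ in an open set ${\cal O}\subset\Omega$, the equation
\begin{equation}
(T+Q(t)-M)u\approx0 .
\label{eq}\end{equation}
Here $Q(t)$ is multiplication by a function of $y$, and near $t_0$
\begin{equation}
\|\partial_t^kQ\|\le C_k\gamma B^{-1}L^{-k},\qquad k\ge0 .
\label{Q}\end{equation}

Let $\Gamma\subset[-Cp^2,Cp^2]$ be an interval. We call a cut-off $\theta(y)$ {\it admissible} if, for every $k$, there are uniformly bounded cut-offs $\theta_0=\theta,\theta_1,\dots,\theta_k$ with the following properties. They are supported in ${\cal O}$, and $\theta_{i+1}=1$ in a neighbourhood of $\supp\theta_i$. The vectors $\chi\theta_iu$, $T\chi\theta_iu$ and $M\chi\theta_iu$ are tempered, with a power of $N$ independent of $k$. Finally,
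\begin{equation}
\|[T,\theta_i]f\|\le CB^{-1}\big(\|(T-\mu)f\|+\gamma\|f\|\big),\qquad\mu\in\Gamma .
\label{adm}\end{equation}
If ${\cal O}=\Omega$, we may take $\theta_i=1$.

\begin{proposition}\label{Gap}
Suppose that $\|(T-\mu)f\|\ge c\gamma\|f\|$ for all $\mu\in\Gamma$ and all $f$ from the domain of $T$ which are supported in ${\cal O}$. Then $P(\Gamma)\chi\theta u\approx0$ for all $\chi$ and all admissible $\theta$.
\end{proposition}

\pf Fix $k$. Choose $\chi_0=\chi,\chi_1,\dots,\chi_k$ such that $\chi_{i+1}=1$ in a neighbourhood of $\supp\chi_i$, and let $\Gamma_i$ be the $ic\gamma/(2k)$-neighbourhood of $\Gamma$. Our assumption and (\ref{adm}) remain true, with other constants, for $\mu\in\Gamma_k$. Put
\[
u_i=P(\Gamma_i)\chi_i\theta_iu,\qquad d_i=\|(T-M)u_i\| .
\]
The operator $M$ acts in $t$ only, so that $u_i$ is supported in ${\cal O}$ as a function of $y$. In the spectral representation of $M$ we see that
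\[
\gamma\|u_i\|\le Cd_i,\qquad\|[T,\theta_{i-1}]u_i\|\le CB^{-1}d_i .
\]
By (\ref{eq}),
\[
(T-M)u_i\approx P(\Gamma_i)\big(\chi_i[T,\theta_i]-[M,\chi_i]\theta_i-\chi_iQ\theta_i\big)u .
\]
In the right-hand side $u$ can be replaced by $\chi_{i+1}\theta_{i+1}u$ and then, according to Lemma~\ref{Pse}, by $u_{i+1}$. It follows from (\ref{ell}) and (\ref{sc}) that $\|P(\Gamma_i)[M,\chi_i]\|\le C\gamma/B$. Hence $d_i\le CB^{-1}d_{i+1}+O(N^{-\infty})$. Since $d_k$ is tempered and $k$ is arbitrary, $d_0$ and $u_0$ are negligible. $\quad\Box$

\medskip

Now we can cut a solution along the gaps.

\begin{proposition}\label{Fil}
Let $X$ be an interval or a half-line. Suppose that each of its finite ends is the centre of an interval $\Gamma$ of length $c\gamma$ to which Proposition~\ref{Gap} applies with a given $\theta$. Put $v=P(X)\chi\theta u$. Then $av\approx P(X)a\chi\theta u$ for $a\in{\cal A}$ of order zero, and, on any $t$-interval where $\chi=1$,
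\begin{equation}
(T+Q-M)v\approx P(X)\chi[T,\theta]u .
\label{fil}\end{equation}
\end{proposition}

\pf The first assertion follows from (\ref{com}). Let $\tilde\chi=1$ on $\supp\chi$ and $f=\tilde\chi\theta u$. By (\ref{eq}) and (\ref{com}), we have $v\approx\chi P(X)f$ and
\begin{align*}
(T-M)v&\approx P(X)\big(\chi[T,\theta]u-[M,\chi]f-\chi Qf\big)\\
&\approx P(X)\chi[T,\theta]u-[M,\chi]P(X)f-Q\chi P(X)f .
\end{align*}
The middle term vanishes where $\chi=1$. $\quad\Box$

\section{The mirror}

{\bf 4.1.} Fix a type $m$ and numbers $A\ge1$, $\epsilon\in(0,1/10]$. From now on constants may depend on them. For $N=n+\nu+1/2$ put
\[
B=N^\epsilon,\qquad w=NB^{-5},\qquad N'=N^{1/\epsilon}.
\]
We begin with the coordinates. Let $G$ be the entire function such that
\[
G''(\zeta)=\pi^{-1/2}BN^{-1}\exp(-B^2\zeta^2/N^2),\qquad G(-\infty)=G'(-\infty)=0 .
\]
Then $G(\zeta)=\zeta+G(-\zeta)$. Set
\[
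\Lambda(\zeta)=\frac\zeta N-\Big(\frac1N+\frac1{N'}\Big)G(\zeta),\qquad F(\zeta)=w\int_{-\infty}^\zeta e^{\Lambda},\qquad J(t)=F'(t),\quad t\in\R .
\]
Up to factors $1+O(N^{-\infty})$, the function $J$ equals $we^{t/N}$ for $t\le-N/4$ and $we^{-t/N'}$ for $t\ge N/4$. For $|t|\le N$ it is of order $w$. So $z=F(t+iy)$ are almost exactly polar coordinates, centred at the origin for $t\le-N/4$ and at the distant point $F(+\infty)$ for $t\ge N/4$. The exact polar coordinates at the origin are
\begin{equation}
z=F_0(t+iy)=wNe^{(t+iy)/N},\qquad0<y<\pi N .
\label{pol}\end{equation}

Let $\beta(t)$ be a fixed smooth non-increasing function of $t/N$ which equals $1$ for $t\le N$ and $N/t$ for $t\ge2N$. Put $\lambda=N/\beta$ and $Y=\kappa/\beta$. Define $t_-<0<t_+$ by
\[
J(t_-)=(16A)^{-1/2},\qquad J(t_+)=(16A)^{-1/2}B .
\]
Note that $t_+\le CN'\log N$. If $t\le t_++3N'$ and $|\zeta-t|\le\lambda(t)B^{-3}$, then
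\begin{equation}
|\Lambda'(\zeta)|\le C\lambda(t)^{-1}\log N,\qquad|\Lambda''(\zeta)|\le CBN^{-2},\qquad F'(\zeta)=J(t)(1+o(1)),
\label{cx}\end{equation}
and $\Lambda''(\zeta)$ is negligible if $t\ge N$. Since $\Lambda'\le1/N$ on the real line and $J$ decreases for $t\ge N$, we also have
\begin{equation}
F(t)\ge\lambda(t)J(t)/2 .
\label{low}\end{equation}

Consider the strip $\Pi=\{-3N\le t\le t_++2N',\ |y|\le Y(t)\}$. Using a cut-off depending on $t/N$, we join $F_0$ and $F$ into a map $\tilde F$ of $\Pi$ which equals $F_0$ for $t\le-N$ and $F$ for $t\ge-N/2$. The difference $\tilde F-F$ is negligible together with all derivatives. By (\ref{cx}), the Jacobi matrix of $\tilde F$ is $J(t)(I+o(1))$ on a convex set containing $\Pi$, so that $\tilde F$ is injective. By (\ref{cx}) and (\ref{low}), $|\arg\tilde F|\le3\kappa/N$ on $\Pi$. Therefore the {\it tubes}
\begin{equation}
z=e^{iy_j/N}\tilde F(t+iy),\qquad(t,y)\in\Pi,\qquad j=1,\dots,n,
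\label{tub}\end{equation}
are disjoint, and $\im z\ge c|z|/N$ in each of them. For $t\le-N$ the coordinates (\ref{tub}) differ from (\ref{pol}) only by the shift of $y$ by $y_j$.

\medskip

{\bf 4.2.} The potential has the form $J^{-2}W$. For $t\le-2N$ we use coordinates (\ref{pol}) and set $W=W_{b(t)}(y)$. Here $b$ is smooth and non-decreasing, $b(t)=e^{t/N}$ for $t\le-6N$, $b=1$ on $[-5N,-4N]$ and $b=B$ for $t\ge-3N$. It is a fixed function of $t/N$ for $t\le-4N$, and so is $(b-1)/(B-1)$ for $t\ge-4N$.

Let $\chi_*$ be a fixed smooth function of $t/N$ with values in $[0,1]$, which equals $1$ for $t\le-2N$ and $0$ for $t\ge-3N/2$. Put
\[
W^{\rm g}(t,y)=B^2\big({\cal W}_{\beta(t),\ell(t)}(By)+C_1\beta(t)\big)\ge0,\qquad\ell=B\chi_* .
\]
Choose $\theta_*\in C_0^\infty(-1,1)$ such that $0\le\theta_*\le1$ and $\theta_*=1$ on $[-3/4,3/4]$. For $t\ge-3N$ we set
\[
W=\theta_*(y/Y)W^{\rm g}+\big(1-\theta_*(y/Y)\big)C_0B^2\chi_*
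\]
in each tube, and $W=C_0B^2\chi_*$ outside of the tubes. According to (\ref{match}), the two definitions agree for $-3N\le t\le-2N$. Finally, $V_N$ is the product of $J^{-2}W$ by a smooth cut-off which equals $1$ for $t_--N\le t\le t_++N'$ and vanishes outside of $(t_--2N,t_++2N')$. Clearly, $V_N\ge0$, and $V_N$ is supported in the shell
\begin{equation}
\Sigma=\{r<|x|<R\},\qquad r=N/(40\sqrt A),\quad R=N^{2/\epsilon},
\label{shell}\end{equation}
and even in its part $|x|\le R/2$.

Let us estimate $V_N$.
\begin{itemize}
\item If $t\le-6N$, then $W\le CJ/w$ and $|x|\le CNJ$, whence $|x|V_N\le CB^5$.
\item If $-6N\le t\le N'$, then $J\ge cw$, $W\le CB^2N/\lambda$ and $|x|\le Cw\lambda$, whence $|x|V_N\le CB^7$.
\item If $t\ge N'$, then $J\ge cB$, $W\le CB^2N/N'$ and $N'\le|x|\le CwN'$, whence $|x|V_N\le CN^2\le C|x|^{2\epsilon}$.
\end{itemize}
Each differentiation in $x$ adds to these bounds a factor $C\tilde b/J$ in coordinates (\ref{pol}) and a factor $CB/J$ in the tubes. Both factors are bounded. At a distance less than $c$ from the $x_1$-axis $V_N$ is radial, and hence it is smooth on $\R^d$. Since $B\le C|x|^\epsilon$ on $\Sigma$, we obtain
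\begin{equation}
|\partial^\alpha V_N(x)|\le C_\alpha|x|^{-1+7\epsilon}.
\label{VN}\end{equation}

{\bf 4.3.} Let $0\le E\le A$. Suppose that a function $u\in H^2_{loc}(\R^d)$ has the angular dependence of a sector of type $m$ and that
\begin{equation}
\|(-\Delta+V_N-E)u\|_\Sigma\le e^{-N}\|u\|_\Sigma ,
\label{qs}\end{equation}
where $\|\cdot\|_\Sigma$ is the norm in $L_2(\Sigma)$. We normalize $u$ by $\|u\|_\Sigma=1$. Then its $H^2$-norm over the region $2r\le|x|\le R/2$ is bounded. We keep the letter $u$ for the corresponding function of $(t,y)$. The passage from $x$ to $(t,y)$ changes all norms by tempered factors only, so that the temperedness assumptions of subsection 3.2 are satisfied.

For $t_0\in[t_-,t_+]$ put $L=\lambda(t_0)B^{-4}$ and $p=J(t_0)+1$. We distinguish two zones, which have the point $t_*=-5N/2$ in common.

\smallskip

{\it The inner zone, $t_0\le t_*$.} Here we use coordinates (\ref{pol}), and
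\[
\gamma=\min\{b(t_0),1\},\qquad T=T_0+W_{b(t_0)},\qquad Q=W_{b(t)}-W_{b(t_0)}.
\]
Multiplying (\ref{half}) by $|F_0'|^2\approx J^2$, we obtain equation (\ref{eq}) on ${\cal O}=\Omega=(0,\pi N)$. Since $p$ is of order $w\gamma$, conditions (\ref{sc}) follow from (\ref{cx}) and the Cauchy estimates. By construction, $\|\partial_t^kW\|\le C_k\gamma(B^3/N)^k$ for $k\ge1$, which gives (\ref{Q}). Put
\[
X_{t_0}=(-\infty,\mu(b(t_0))),\qquad v_{t_0}=P(X_{t_0})\chi_{t_0}u .
\]
Here and below $\chi_{t_0}\in{\cal A}$ equals $1$ for $|t-t_0|\le6L$. By Lemma~\ref{Lat}, Proposition~\ref{Gap} applies to the $c_1\gamma/2$-neighbourhood of $\mu(b(t_0))$.

\smallskip

{\it The outer zone, $t_0\ge t_*$.} Here we work in one tube, $Y=Y(t_0)$, $\Omega=\R$ and
\[
\gamma=B^2\beta(t_0),\qquad T=-\partial_y^2+W^{\rm g}(t_0,y).
\]
Conditions (\ref{sc}) hold because $cB\le p\le Cw$. Let us multiply (\ref{half}) by $|F'|^2$. The replacement of $\tilde F$ by $F$ changes the coefficients of the operator by negligible terms. So we obtain equation (\ref{eq}) for $|y|<2Y/3$ with $Q=W^{\rm g}(t,y)-W^{\rm g}(t_0,y)+q$, where
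\[
q=(W^{\rm g}-EJ^2)\big(|F'|^2J^{-2}-1\big)+(\nu^2-1/4)|F'|^2\big(\im e^{iy_j/N}F\big)^{-2}.
\]
We extend $Q$ by zero to other values of $y$. The function
\[
|F'|^2J^{-2}=\exp\big(\Lambda(t+iy)+\Lambda(t-iy)-2\Lambda(t)\big)
\]
equals $1+O(BN^{-2})$ for $t\le2N$, and it equals $1+O(N^{-\infty})$ for larger $t$. Thus the first term of $q$ is $O(B^{-9})$ in the first case and is negligible in the second. By (\ref{low}), the second term is $O(J^2N^2F(t)^{-2})=O(\beta^2)$. The factors containing $F$ extend holomorphically in $t$ to the disc $|t-t_0|\le\lambda B^{-3}/2$ with the same bounds. Hence $|\partial_t^kq|\le C_k\beta L^{-k}$ for all $k$. Together with the estimates $|\partial_t^kW^{\rm g}|\le C_k\gamma(B^3/\lambda)^k$, $k\ge1$, this gives (\ref{Q}).

Condition (\ref{adm}) holds for all $|\mu|\le CB^2$ and all cut-offs varying on the scale $Y$. Indeed, $\|[T,\theta]f\|\le C\beta(\|f'\|+\|f\|)$, and
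\begin{equation}
\|f'\|^2\le C\big((Tf,f)+\|f\|^2\big)\le C\big(B^{-1}\|(T-\mu)f\|+B\|f\|\big)^2 .
\label{der}\end{equation}
Put $\mu_{\rm g}=B^2(1+C_1\beta(t_0))$. The operator $T$ is unitarily equivalent, by dilation, to $B^2({\cal T}-1)+\mu_{\rm g}$. So Lemma~\ref{Gui} allows us to apply Proposition~\ref{Gap} in two cases:
\begin{itemize}
\item[(a)] ${\cal O}=\{|y|<2Y/3\}$ and $\Gamma=\{c_2\gamma\le\pm(\mu-\mu_{\rm g})\le3c_2\gamma\}$;
\item[(b)] ${\cal O}=\{0<|y|<2Y/3\}$ and $\Gamma=\{|\mu-\mu_{\rm g}|\le3c_2\gamma\}$.
\end{itemize}
We set
\[
X_{t_0}=(\mu_{\rm g}-2c_2\gamma,\mu_{\rm g}+2c_2\gamma),\qquad\theta_{t_0}(y)=\theta_*(2y/Y),\qquad v_{t_0}=P(X_{t_0})\chi_{t_0}\theta_{t_0}u .
\]
This is done in each tube, and $v_{t_0}$ is extended by zero outside of the tubes.

We will use that a negligible function whose second derivative in one of the variables is tempered has a negligible first derivative in this variable.

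\begin{lemma}\label{Loc}
The functions $v_{t_0}$ have the following properties.
\begin{itemize}
\item[\rm(i)] $(-\Delta+V_N-E)v_{t_0}\approx0$ for $|t-t_0|\le5L$.
\item[\rm(ii)] If $t_0$ and $t_0'$ lie in the same zone and $|t_0-t_0'|\le L$, then $v_{t_0}\approx v_{t_0'}$ for $|t-t_0|\le3L$.
\item[\rm(iii)] The two definitions of $v_{t_*}$ differ by a negligible function.
\item[\rm(iv)] $v_{t_-}\approx\chi_{t_-}u$ and $v_{t_+}\approx0$.
\end{itemize}
\end{lemma}

\pf (i) This is relation (\ref{fil}). In the inner zone $\theta=1$. In the outer zone the right-hand side of (\ref{fil}) is negligible by (b), since $\theta_{t_0}'$ is supported in the set $3Y/8\le|y|\le Y/2$.

(ii) Let $\chi=1$ for $|t-t_0|\le3L$ and $\chi=0$ for $|t-t_0|\ge4L$. By Proposition~\ref{Fil},
\[
\chi v_{t_0}-\chi v_{t_0'}\approx P(X_{t_0})\chi\theta_{t_0}u-P(X_{t_0'})\chi\theta_{t_0'}u ,
\]
where the cut-offs in $y$ are absent in the inner zone. The ends of $X_{t_0}$ and $X_{t_0'}$ differ by $O(\gamma/B)$. So the symmetric difference of these intervals lies in the intervals $\Gamma$ found above, and its contribution is negligible. The contribution of $\theta_{t_0}-\theta_{t_0'}$ is negligible by (b).

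(iii) We work in coordinates (\ref{pol}), where $T=T_0+W_B$ and $Q=0$ near $t_*$. Let $X^{\rm in}\supset X^{\rm out}$ be the two intervals and $\chi=\chi_{t_*}$. The centre of $X^{\rm out}$ is $(C_0-1)B^2$. By Lemma~\ref{Lat}, the distance from $X^{\rm in}\setminus X^{\rm out}$ to the spectrum of $T$ is at least $c_1$. Proposition~\ref{Gap} applies with $\gamma=1$ to the part of this set lying in $[-w^2,\infty)$. It applies with $\gamma=p^2=h$ to the intervals $[-2h,-h]$, where $w^2\le h\le N^k$ and $k$ is fixed. The remaining half-line contributes at most $N^{-k}\|M\chi u\|$. Since $k$ is arbitrary, $P(X^{\rm in})\chi u\approx P(X^{\rm out})\chi u$.

Next, let ${\cal O}=\{y:\min_j|y-y_j|>\kappa/4\}$. On this set $W_B=C_0B^2$, so that $T-\mu\ge B^2/2$ on functions supported there, for all $\mu\in X^{\rm out}$. The cut-off $\theta=1-\sum_j\theta_{t_*}(y-y_j)$ is admissible with $\gamma=B^2$, because, by (\ref{H1}), estimate (\ref{der}) holds for the norm of $f'$ over $\cup I_j$. Thus $P(X^{\rm out})\chi\theta u\approx0$ by Proposition~\ref{Gap}.

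(iv) Near $t_-$ we have $EJ^2\le1/4$, and the complement of $X_{t_-}$ lies in $[1/2,\infty)$. Near $t_+$ we have $EJ^2\le B^2/4$, and $X_{t_+}$ lies in $[B^2/2,\infty)$. It remains to use Lemma~\ref{For}. $\quad\Box$

\medskip

{\bf 4.4.} Choose points $t_-=t_1<\dots<t_{i_*}=t_+$, one of which is $t_*$, in such a way that $L(t_i)/3\le t_{i+1}-t_i\le L(t_i)$. Their number is tempered. Let $\eta_i(t)$ be a partition of unity with tempered derivatives such that $\supp\eta_i\subset(t_{i-1},t_{i+1})$; the supports of the first and of the last functions are half-lines. Put
\[
v=\eta_1u+\sum_{1<i<i_*}\eta_iv_{t_i}.
\]
By Lemma~\ref{Loc}, the functions multiplied by $\eta_i$ and $\eta_{i+1}$ (the last of them is zero) differ by a negligible term on $[t_i,t_{i+1}]$. The same is true for their first derivatives in $t$. Since $\eta_i+\eta_{i+1}=1$ there, the terms of $(-\Delta+V_N-E)v$ containing derivatives of the $\eta_i$ cancel up to a negligible error. The other terms are negligible by assertion (i) and (\ref{qs}). Taking (\ref{VN}) into account, we arrive at the main result of this section.

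\begin{theorem}\label{Mir}
Let $m$, $A\ge1$, $\epsilon\in(0,1/10]$ and $K$ be given, and let $N=n+\nu+1/2$ be sufficiently large. Then the axial potential $V_N\ge0$ is smooth and compactly supported in the shell $(\ref{shell})$, and
\[
|\partial^\alpha V_N(x)|\le|x|^{-1+8\epsilon},\qquad|\alpha|\le K .
\]
Suppose that $0\le E\le A$ and that $u\in H^2_{loc}(\R^d)$ is a function of type $m$ satisfying $(\ref{qs})$. Then there exists $v\in H^2(\R^d)$ such that $v=u$ for $|x|\le2r$, $v=0$ for $|x|\ge R/2$, and
\[
\|(-\Delta+V_N-E)v\|_{|x|>r}\le N^{-K}\|u\|_\Sigma .
\]
\end{theorem}

\section{The point spectrum}

{\bf 5.1.} We now place mirrors one after another. If a mirror has outer radius $R$, then the next one receives the least possible parameter $N\ge R^2$. A {\it round of level $l$}, $l\ge10$, consists of one mirror for each type $m\le l$, all with $A=l$ and $\epsilon=1/l$. A round of level $l$ will be followed by a round of level $l$ or $l+1$. So there is a number $P_l$, depending on $l$ only, such that for a mirror of level $l$ with parameter $N$ all radii in its round and in the next one are at most $N^{P_l}$.

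Choose $N(l)$ in such a way that, for $N\ge N(l)$, Theorem~\ref{Mir} holds for all $m\le l$ with $K=lP_l$, and moreover
\[
r\ge N^{1/2},\qquad e^{-r^2}\le e^{-N}\le N^{-K}.
\]
We start with $l=10$ and $N\ge N(10)$. We raise the level from $l$ to $l+1$ at the beginning of the first round for which $N\ge N(l+1)$. Then the levels tend to infinity and the shells are disjoint. Let $V^0$ be the sum of all the mirrors. It satisfies (\ref{all}), and so does the potential of the operator
\[
H_\tau=-\Delta+V^0+\tau g^2,\qquad g(x)=e^{-|x|^2/2},\qquad0\le\tau\le1 .
\]
We will prove Theorem~\ref{Main} for $H=H_\tau$ and almost all $\tau$.

\medskip

{\bf 5.2.} Fix $m$ and number the mirrors of type $m$ by $j=1,2,\dots$. Let $l_j$ be their levels, and let $r_j$, $R_j$ be their radii. Denote by $D_j$ the operator $-\Delta+V^0$ in the ball $|x|<R_{j+1}$ with the Dirichlet boundary condition. Since $V^0\ge0$, it has $O(R_{j+1}^{2d})$ eigenvalues below $l_j+1$. Put
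\[
{\cal E}_j=\{E\in[0,l_j]:{\rm dist}(E,{\rm spec}\,D_j)\le R_{j+1}^{-l_j/2}\},\qquad{\cal F}_j=\bigcup_{i\ge j}{\cal E}_i .
\]
These sets do not depend on $\tau$, and the Lebesgue measure of ${\cal F}_j$ is $O(R_{j+1}^{-\infty})$.

\begin{lemma}\label{Dec}
Let $0\le E\le l_j$ and $E\notin{\cal F}_j$. If $u$ is a polynomially bounded solution of type $m$ of the equation $H_\tau u=Eu$, then $u\in L_2(\R^d)$ and
\begin{equation}
\|u\|_{|x|>R_j}\le3\sum_{i\ge j}R_{i+1}^{-l_i/2}\|u\|_{|x|<R_{i+1}}.
\label{tail}\end{equation}
\end{lemma}

\pf Condition (\ref{qs}) is satisfied in the $i$-th shell for every $i\ge j$, because $\tau g^2\le e^{-r_i^2}$ there. Let $v_i$ be the function given by Theorem~\ref{Mir}. The difference $v_{i+1}-v_i$ belongs to the domain of $D_i$ and vanishes for $|x|\le2r_i$. For $r_i<|x|\le r_{i+1}$ we have $(-\Delta+V^0-E)v_{i+1}=-\tau g^2u$. Therefore, by Theorem~\ref{Mir} and our choice of $K$,
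\[
\|(D_i-E)(v_{i+1}-v_i)\|\le3R_{i+1}^{-l_i}\|u\|_{|x|<R_{i+1}}.
\]
Since $E\notin{\cal E}_i$, the norm of $v_{i+1}-v_i$ does not exceed the $i$-th term in the right-hand side of (\ref{tail}). This series converges because $l_i\to\infty$ and $R_{i+1}\ge R_i^2$. Thus $v_i$ converge in $L_2(\R^d)$. Their limit is $u$, and $v_j=0$ for $|x|>R_j$. $\quad\Box$

\medskip

The right-hand side of (\ref{tail}) is $O(R_{j+1}^{-\infty})$ as $j\to\infty$. So a solution from Lemma~\ref{Dec} decays faster than any power of $|x|$. Since all derivatives of the potential are bounded, it belongs to the Schwartz class.

\medskip

{\bf 5.3.} To exclude the exceptional energies, we use the spectral averaging estimate (\cite{CH}, Corollary 4.2): for any Borel set $X$ and any $\psi\in L_2(\R^d)$,
\[
\int_0^1\|{\bf 1}_X(H_\tau)g\psi\|^2d\tau\le C|X|\,\|\psi\|^2 .
\]
Let $\psi_1,\psi_2,\dots$ be the Hermite functions ordered by their degrees, and
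\[
S_j(\tau)=\sum_kk^{-2}\|{\bf 1}_{{\cal F}_j}(H_\tau)g\psi_k\|^2 .
\]
The integral of $S_j$ is $O(R_{j+1}^{-\infty})$. Hence, for almost all $\tau$, we have $S_j(\tau)=O(R_{j+1}^{-\infty})$ for every $m$. Fix such a $\tau$ and put $H=H_\tau$. If $f\in C_0^\infty(\R^d)$, then the Hermite coefficients of $g^{-1}f$ decay rapidly, and so
\begin{equation}
\|{\bf 1}_{{\cal F}_j}(H)f\|=O(R_{j+1}^{-\infty}).
\label{exc}\end{equation}
Let ${\cal F}$ be the union over $m$ of the sets $\cap_j{\cal F}_j$. It follows from (\ref{exc}) that ${\bf 1}_{\cal F}(H)=0$.

For almost all $E$ with respect to the spectral measure of $H\geq 0$, the equation $Hu=Eu$ has a non-zero polynomially bounded solution (\cite{S1}, \S C.5). Its components in the sectors are also polynomially bounded solutions, and at least one of them is not zero. If $E\notin{\cal F}$, then this component lies in $L_2(\R^d)$ by Lemma~\ref{Dec}. Thus the spectral measure is carried by the eigenvalues of $H$, that is, the spectrum is pure point. Choose an orthonormal basis of eigenfunctions in each sector. No eigenvalue belongs to ${\cal F}$, and therefore all of them are Schwartz functions.

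It remains to check (\ref{dyn}). We may suppose that $f\in C_0^\infty(\R^d)$ lies in one sector; for $d=2$ there are only two sectors. Let $l_j\ge A$. Consider the elements of the basis of this sector whose eigenvalues belong to $[0,A]\setminus{\cal F}_j$. By (\ref{tail}), their norms over the region $|x|>R_j$ are uniformly $O(R_{j+1}^{-\infty})$. Consequently, for large $j$ their number is at most
\[
2\,{\rm Tr}\,\big({\bf 1}_{|x|<R_j}{\bf 1}_{[0,A]}(H)\big)\le2e^A\,{\rm Tr}\,\big({\bf 1}_{|x|<R_j}e^{-H}\big)\le CR_j^d ,
\]
where we used that the potential is non-negative. Combining this with (\ref{exc}), we find that
\[
\sup_{t\in\R}\|e^{-itH}{\bf 1}_{[0,A]}(H)f\|_{|x|>R_j}=O(R_{j+1}^{-\infty}).
\]
Summation over the shells $R_j<|x|\le R_{j+1}$ gives (\ref{dyn}). Theorem~\ref{Main} is proved.

\end{document}
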